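\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs,fullpage,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\sP}{\mathscr P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bp}{\mathbf p}
\newcommand{\GS}{\mathrm{GS}}
\newcommand{\out}{\mathrm{out}}
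\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\dlog}{dlog}

\title{Loop mirrors without maximal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Budur identified the degree-zero loop cohomology of a positive log Calabi--Yau pair with a specialization of the Gross--Siebert mirror algebra, assuming that the boundary is maximal and the mirror is smooth. We remove both assumptions and restore the curve classes. For every positive pair the trace pairing is nondegenerate, the Gross--Siebert structure constants are nonnegative integers, and the mirror is normal with rational singularities. For an arbitrary smooth affine variety with a logarithmic volume form, we determine the radical of the trace pairing and identify the two algebras modulo their radicals. The proof reduces modulo a prime and uses a congruence for counts of rational curves.
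\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the functions on the mirror of an affine log Calabi--Yau variety $X$ can be constructed from $X$ itself. Gross and Siebert \cite{GS} do this by counting punctured logarithmic curves in a compactification. Budur \cite{B} does it by colliding formal loops in $X$. His loop cohomology $LH^*_\Omega(X)$ is a graded algebra whose degree-zero part has a canonical theta basis.

By \cite[Theorem~1.9]{B}, the two constructions agree after specializing the curve classes, provided that the boundary has a zero-dimensional stratum and the loop mirror is smooth. The proof reconstructs both products from their traces. To show that the trace pairing is nondegenerate, it realizes every vector field on the mirror by a loop class, and this uses both hypotheses. We give a different proof of nondegeneracy which uses neither.

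\subsection{Comparison with the Gross--Siebert mirror}
A \emph{positive log Calabi--Yau pair} consists of a smooth connected projective complex variety $M$ of dimension $n\ge1$ and a reduced SNC divisor $D\in|-K_M|$ which is the support of an effective ample divisor $A$. Put $X=M\setminus D$ and fix a volume form $\Omega$ with divisor $-D$.

A \emph{stratum} is a connected component $S$ of some $\bigcap_{i\in I}D_i\setminus\bigcup_{j\notin I}D_j$. This includes $S=X$. A \emph{label} $p$ is a stratum together with a positive contact order along each $D_i$ containing it. The label with stratum $X$ is denoted by $0$. Set
\[
R_X=LH^0_\Omega(X)=\bigoplus_p\Q\,\vartheta_p,\qquad \check X=\Spec(R_X\otimes_\Q\C),
\]
and let the \emph{trace} $\epsilon:R_X\to\Q$ be the coefficient of $\vartheta_0=1$.

The Gross--Siebert algebra $R^{\GS}$ is free over the ring $\Q[Q]$ of a monoid $Q$ of numerical curve classes, with basis $\vartheta_p^{\GS}$. Write $R^{\GS,1}$ for its specialization at $q^\beta=1$. For $k\ge2$ and nonzero labels $\bp=(p_1,\dots,p_k)$, consider the logarithmic descendant
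\[
L_\beta(\bp)=\int_{[\overline{\cM}^{\log}_{0,k+1}((M,D),\beta;\,p_1,\dots,p_k,0)]^{\mathrm{vir}}}\psi_{\out}^{k-2}\operatorname{ev}_{\out}^*[\mathrm{pt}].
\]

\begin{theorem}[The comparison for all positive pairs]\label{thm:main}
Let $(M,D)$ be any positive log Calabi--Yau pair.
\begin{enumerate}[(i)]
\item The pairing $(a,b)\mapsto\epsilon(ab)$ on $R_X$ is nondegenerate.
\item The map $\vartheta_p\mapsto\vartheta_p^{\GS}$ is an isomorphism of unital algebras $R_X\xrightarrow{\sim}R^{\GS,1}$.
\item For $k\ge2$ and nonzero labels, $\epsilon(\vartheta_{p_1}\cdots\vartheta_{p_k})=\sum_\beta L_\beta(\bp)$. For every choice of distinct $c_1,\dots,c_k\in\C$, this is the number of maps $\Pj^1\to M$ which send $\infty$ to the geometric generic point of $X$, have label $p_i$ at $c_i$, and meet $D$ nowhere else.
\end{enumerate}
\end{theorem}

This is the full conclusion of \cite[Theorem~1.9]{B} without its two hypotheses. It applies, for example, to every Fano manifold with an SNC anticanonical divisor, including a smooth one. When the boundary is not maximal, $\check X$ has smaller dimension than $X$.

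\subsection{Curve classes and singularities}
The specialization $q^\beta=1$ can also be removed. Choose line bundles $L_1,\dots,L_\rho$ whose classes form a basis of $\operatorname{Pic}(M)$ modulo numerical equivalence, and embed $Q\subset\Z^\rho$ by taking degrees. Let $\widetilde X$ be the fiber product over $X$ of these line bundles with their zero sections removed. It is again the interior of a positive log Calabi--Yau pair, whose labels are the pairs $(p,\lambda)$ with $\lambda\in\Z^\rho$.

\begin{theorem}[The comparison with curve classes]\label{thm:classes}
There is an algebra isomorphism
\[
R_{\widetilde X}\xrightarrow{\ \sim\ }R^{\GS}\otimes_{\Q[Q]}\Q[\Z^\rho],\qquad \vartheta_{(p,\lambda)}\longmapsto q^{-\lambda}\vartheta_p^{\GS}.
\]
In particular, all Gross--Siebert structure constants of a positive log Calabi--Yau pair are nonnegative integers.
\end{theorem}

\begin{theorem}[Singularities of the loop mirror]\label{thm:sing}
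For every positive log Calabi--Yau pair, $\check X$ is an irreducible normal Cohen--Macaulay variety with rational singularities. The theta classes span a subring $R_\Z\subset R_X$, and $R_\Z/\ell R_\Z$ is strongly $F$-regular for all but finitely many primes $\ell$.
\end{theorem}

This includes the normality conjecture \cite[Conjecture~16.9]{B}. For maximal boundary, $\check X$ is Gorenstein by \cite[Theorem~1.7]{B}, so its singularities are canonical.

\subsection{Arbitrary logarithmic volume forms}
We work in a wider setting. Let $D$ be any reduced SNC divisor which is the support of an effective ample divisor, and let $\Omega\in H^0(M,K_M+D)$ have no zeros on $X$. Every smooth connected affine variety with a nowhere-vanishing logarithmic volume form arises in this way.

Call $D_i$ \emph{essential} if $\Omega$ has a pole along it. Call a stratum, and each of its labels, essential if all the $D_i$ containing it are essential. Both $R_X$ and $R^{\GS}$ have theta bases indexed by the essential labels. An essential stratum is \emph{accessible} if some map $\Pj^1\to M$ through the geometric generic point of $X$ meets it and avoids all inessential divisors.

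\begin{theorem}[The radical of the trace]\label{thm:radical}
In this setting the following hold.
\begin{enumerate}[(i)]
\item The radical of $(a,b)\mapsto\epsilon(ab)$ on $R_X$ is spanned by the $\vartheta_p$ whose stratum is not accessible.
\item The map $\vartheta_p\mapsto\vartheta^{\GS}_p$ identifies the trace radicals of $R_X$ and $R^{\GS,1}$, and induces an algebra isomorphism of the quotients.
\item Every essential stratum is accessible if $\operatorname{div}\Omega=-D$, or if $X$ contains a dense open torus on which $\Omega$ is invariant.
\end{enumerate}
\end{theorem}

\subsection{Earlier work and the method}
Nondegeneracy of the trace belongs to the Frobenius structure conjecture of Gross, Hacking, and Keel \cite{GHK}. Versions of that conjecture were proved by Mandel for cluster pairs \cite{M1} and by Keel and Yu for affine varieties containing a torus \cite{KY}. Johnston identified the Keel--Yu and Gross--Siebert algebras, and showed that $L_\beta$ is a naive count under assumptions which include maximal boundary \cite{J1}. Weak forms of the conjecture omit nondegeneracy and were formulated without maximal boundary in \cite{M2,GS}. The weak Gromov--Witten form is a theorem of Johnston \cite{J2}, which we use. For maximal boundary, Keel, White, and Yu construct a non-archimedean mirror with nonnegative integral structure constants and prove that it is normal and log canonical \cite{KWY}. Reconstruction of a product from its two-input and three-input traces is taken from \cite{KY,J1,B}.

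Our proof has three parts. First, the loop trace counts rational curves for \emph{every} position of the marked points. Placing them at the $\ell$th roots of unity shows that the radical modulo $\ell$ is stable under the operator $\kappa$ which divides labels by $\ell$. This operator is modeled on the Frobenius splitting of a Laurent polynomial ring, which Benito, Muller, Rajchgot, and Smith used to prove $F$-regularity of locally acyclic cluster algebras \cite{BMRS}.

Second, for large $N$, multiplication by $\vartheta_{Nu}$ moves the coefficient of $\vartheta_u$ to that of $\vartheta_{(N+1)u}$ without any correction. This is what one expects from broken lines \cite{GHK}, but we prove it without a wall structure. Combined with $\kappa$, it shows that the radical is spanned by theta classes.

Third, any rational curve through the generic point with essential contacts gives a positive trace. Rational connectedness then leaves no theta class in the radical.

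\subsection{What remains}
The radical can be nonzero outside the log Calabi--Yau case, for example for $\Pj^1\setminus\{0,1,\infty\}$ with $\Omega=dx/x$. When it is nonzero we prove the comparison only modulo the radical, although we expect the algebras themselves to agree. We do not address the polyvector theorem \cite[Theorem~1.8]{B}.

\subsection{Organization}
Section~\ref{sec:cycles} collects the foundations from \cite{B} and expresses iterated products by intersections of cycles. Section~\ref{sec:wedges} studies deformations of loops with generic leading coefficients. Sections~\ref{sec:trace}, \ref{sec:far}, and \ref{sec:radical} carry out the three parts of the proof. Section~\ref{sec:GS} makes the comparison with logarithmic invariants.

\section{Fusion as specialization of cycles}\label{sec:cycles}

From now on $(M,D,A,\Omega)$ is as in Theorem~\ref{thm:radical}. Coefficient fields of loops contain $\C$, and derivations are $\C$-linear.

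A loop $\gamma\in X(K\ls z)$ extends to an arc $\bar\gamma$ in $M$. Its label records the stratum of the center $\bar\gamma(0)$ and the contact orders with the $D_i$. The \emph{weight} $w(p)$ is the order of $A$ along a loop of label $p$. The label $Np$ is obtained by multiplying the contact orders by $N$. The contact scheme $\sP_p$ parametrizes arcs centered in the stratum of $p$ along which each local boundary equation is the prescribed power of $z$ times a unit.

\subsection{Collision families and theta classes}
Let $\Conf_k\subset\A^k$ be the locus of distinct points. We use the following results.

\smallskip\noindent\textbf{(A)} \cite[Proposition~3.8, Definition~6.4, Lemma~6.5]{B}. Fix generators $g_j$ of $\cO(X)$ given by a very ample multiple $m_0A$. For bounds $P_1,\dots,P_k\ge0$ there is an affine scheme $\cZ\to\A^k$ whose $R$-points are the pairs $(a,\gamma)$ with
\[
\gamma\in X\bigl(\cO_a[\textstyle\prod_i(z-a_i)^{-1}]\bigr),\qquad G_a\,g_j(\gamma)\in\cO_a,\qquad G_a=\prod_i(z-a_i)^{m_0P_i}.
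\]
Here $\cO_a$ is the completion of $R[z]$ along $\prod_i(z-a_i)$. For $k=1$ this is $\A^1$ times a pole stage, which is partitioned into the reduced locally closed subschemes $\sP_p$ with $w(p)\le P_1$. Over a diagonal, $\cZ$ is the family with the corresponding bounds added. Where two groups of points are disjoint, it is the product of their families. Thus over each collision stratum it is partitioned into \emph{contact loci}, such as $\Conf_k\times\prod_i\sP_{p_i}$.

\smallskip\noindent\textbf{(B)} \cite[Theorem~7.1, Propositions~7.9 and~8.2, Remark~8.3]{B}. The scheme $\cZ$ is covered by \'etale charts $Y\times\A^\infty$, where $Y$ is affine of finite type over $\A^k$ and $\A^\infty$ has countably many coordinates. Each contact locus pulls back to $V\times\A^\infty$ for a locally closed \emph{piece} $V\subset Y$, smooth over the collision stratum. We may assume that the volume index $\delta$ of the chart is constant. The relative dimension of a nonempty piece is at most $\delta$, with equality exactly when all its labels are essential.

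\smallskip\noindent\textbf{(C)} \cite[Theorems~1.5, 1.6, and~11.1]{B}. For an essential label $p$, the fundamental classes of the closures of the pieces of $\sP_p$ glue to a class $\vartheta_p$. These classes form a basis of the commutative algebra $R_X$, with $\vartheta_0=1$. One has
\begin{equation}\label{eq:leading}
\vartheta_p\vartheta_{p'}=\sum_r\vartheta_r+(\text{terms of weight}<w(p)+w(p')).
\end{equation}
Here $r$ runs over the labels whose contact vector is the sum of those of $p$ and $p'$, and whose stratum lies in the closures of both their strata.

\smallskip
The basis in (C) is stated in \cite{B} for $\operatorname{div}\Omega=-D$. Its construction in \cite[\S15.2, Steps~2--5]{B} applies to our $\Omega$. Indeed, the bound $\dim Y\le\delta$ for a pole stage puts the normalized dualizing complex in nonnegative degrees. Classes of degree zero are therefore sections of a sheaf, so they can be glued and compared on charts. The degree-zero part of the first page has one generator for each essential label, and $\vartheta_p$ lifts it.

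\subsection{Iterated products}
Write $[\vartheta_r]f$ for the coefficient of $\vartheta_r$ in $f$. For essential labels $\bp=(p_1,\dots,p_k)$, take $P_i=w(p_i)$. Let $V\subset Y$ be the piece of $\Conf_k\times\prod_i\sP_{p_i}$, and let $W$ be its reduced closure. If nonempty, $W$ has pure dimension $\delta+k$.

\begin{proposition}\label{prop:multi}
The divisors $a_1=a_2,\ \dots,\ a_{k-1}=a_k,\ a_k=0$ cut $W$ properly in succession. In the resulting cycle, every component of the closure of the piece of $\sP_r$, for $r$ essential, has multiplicity $[\vartheta_r](\vartheta_{p_1}\cdots\vartheta_{p_k})$. In particular, the structure constants of $R_X$ are nonnegative integers.
\end{proposition}

\begin{proof}
The intersections are proper because all fibers of $Y\to\A^k$ have dimension at most $\delta$. The case $k=1$ is immediate.

For $k=2$, the fusion product is defined by Borel--Moore specialization on the finite factors along $a=(s,-s)$ \cite[Lemmas~5.3 and~5.10, Definition~10.4]{B}. Specialization sends a fundamental class to the class of the divisor of $s$ on its closure; see \cite[\S19.2]{F} and \cite[Lemmas~19.7 and~19.10]{B}. Translation of $z$ identifies the family over $\A^2$ with $\A^1$ times this slice. This proves the case $k=2$.

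For $k>2$, every component of the divisor $a_1=a_2$ on $W$ has dimension $\delta+k-1$, so it dominates the diagonal $\A^{k-1}$. Near its generic point, (A) identifies the family with the product of the two-point family and the one-point families at $a_3,\dots,a_k$. Multiplicities are unchanged by smooth pullback, and hence by a change of chart. The divisor is therefore
\[
\sum_r[\vartheta_r](\vartheta_{p_1}\vartheta_{p_2})\,[W_r],
\]
where $W_r$ is the closure of the piece with labels $(r,p_3,\dots,p_k)$. Induction completes the proof.
\end{proof}

\section{Dominant loops and wedges}\label{sec:wedges}

The basic device of this section is to differentiate a loop with respect to its coefficient field. It is a form of the usual argument that rational curves through a general point are free.

\subsection{Dominant loops}
Let $p$ be an essential label with stratum $S$. \emph{Adapted coordinates} are \'etale coordinates $x_1,\dots,x_n$ at the generic point of $S$, consisting of equations for the $D_i\supset S$ and of units. Let $\nu_p$ be the monomial valuation of $\C(X)$ at this point whose weights are the contact orders of $p$. It is trivial for $p=0$, and it determines $p$. We have
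\begin{equation}\label{eq:omega}
\Omega=h\,\dlog x_1\wedge\cdots\wedge\dlog x_n,
\end{equation}
where $h$ is a unit at the generic point of $S$.

\begin{definition}
A loop $\gamma$ is \emph{dominant} if its label $p$ is essential, its center lies over the generic point of the stratum, and the coefficients $c_i$ in $x_i(\gamma)=c_iz^{\nu_p(x_i)}+\cdots$ are algebraically independent over $\C$.
\end{definition}

No nonzero initial form vanishes at such coefficients. Hence
\begin{equation}\label{eq:val}
\ord_zg(\gamma)=\nu_p(g)\qquad(\gamma\text{ dominant},\ g\in\C(X)^\times).
\end{equation}

For a point $\gamma\in X(R)$ and a derivation $\partial$ of $R$, write $\partial\gamma\in\gamma^*T_X$ for the tangent vector $g\mapsto\partial(g(\gamma))$. Derivations of $K$ act coefficientwise on series. For a loop $\gamma$ over $K$ they give sections $\partial\gamma$ of $\bar\gamma^*T_M(-\log D)$.

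\begin{lemma}\label{lem:dominant}
A loop $\gamma$ over $K$ is dominant if and only if there are derivations $\partial_1,\dots,\partial_n$ of $K$ such that
\[
J=\Omega(\partial_1\gamma,\dots,\partial_n\gamma)\in K\ps z
\]
is a unit. In that case the $\partial_j\gamma$ form a basis of $\bar\gamma^*T_M(-\log D)$.
\end{lemma}

\begin{proof}
Use \'etale SNC coordinates at the center. Let the $c_i$ be the leading coefficients of the boundary coordinates and the constant terms of the others. Up to a nonzero factor, $J(0)$ is the product of $\det(\partial_jc_i)$ and the value of the logarithmic form $\Omega$ at the center. That value is nonzero exactly when the label is essential. The determinant can be made nonzero exactly when the $c_i$ are algebraically independent.
\end{proof}

\begin{lemma}\label{lem:global}
Let $f:\Pj^1_K\to M_K$ send $\infty$ to a point over the generic point of $X$. Suppose that $f^{-1}(D)\subset\{c_1,\dots,c_k\}$ with $c_i\in\C$. Then $f^*T_M(-\log D)$ is trivial and the germ of $f$ at each $c_i$ is dominant. If $k=1$, then $f$ is constant.
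\end{lemma}

\begin{proof}
Choose $\partial_1,\dots,\partial_n$ giving a basis of the tangent space at $f(\infty)$. They kill the $c_i$, so the $\partial_jf$ are global sections of $f^*T_M(-\log D)$. The function $\Omega(\partial_1f,\dots,\partial_nf)$ is regular on $\Pj^1_K$ and nonzero at $\infty$, hence a nonzero constant. This proves the first two assertions. If $k=1$, then $(z-c_1)\partial_zf$ is a section of this trivial bundle which vanishes at $\infty$. It is therefore zero.
\end{proof}

\subsection{Wedges}
Put $B=K\ps{t,z}$. A \emph{wedge} with distinct sections $a_1,\dots,a_k\in t\C[t]$ is a point
\[
\gamma\in X\bigl(B[\textstyle\prod_i(z-a_i)^{-1}]\bigr).
\]
Its \emph{output} is the loop at $t=0$. Its \emph{inputs} are the loops over $K\ls t$ obtained by expanding in $z-a_i$.

For $k\le2$, wedges arise from closures as follows. Let $K$ be algebraically closed, and take a $K$-point of a chart $Y\times\A^\infty$ over $a=0$ whose image in $Y$ lies in the closure of a piece $V$ over $\Conf_k$. Curve selection in $Y_K$ gives a $K\ps t$-point through this image with generic point in $V$. Keep the remaining coordinates constant. Since $\cO_a=B$ by Weierstrass division, this gives a point of $X(B[\prod_i(z-a_i)^{-1}])$. Translating $z$ and changing the uniformizer $t$ turns the sections into $0$ if $k=1$, and into $t^e,0$ for some $e\ge1$ if $k=2$.

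\begin{lemma}[A frame along a wedge]\label{lem:frame}
Let $\gamma$ be a wedge with dominant output, and choose $\partial_1,\dots,\partial_n$ for that output as in Lemma~\ref{lem:dominant}. Then $J=\Omega(\partial_1\gamma,\dots,\partial_n\gamma)$ is a unit of $B$, and all inputs are dominant. If a derivation $\partial$ of $B$ preserves each ideal $(z-a_i)$, then $\partial\gamma=\sum_jb_j\,\partial_j\gamma$ with $b_j\in B$.
\end{lemma}

\begin{proof}
A derivation preserving $(z-a_i)$ gives a logarithmic tangent vector along the extension of $\gamma$ over the discrete valuation ring $B_{(z-a_i)}$. Thus the value of $\Omega$ on $n$ such vectors has no pole along any section, and so lies in $B$. The $\partial_j$ are of this kind because they kill the $a_i$. Since $J(0,0)\ne0$, the element $J$ is a unit. The other assertions follow from Lemma~\ref{lem:dominant} and Cramer's rule.
\end{proof}

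The next lemma extends \cite[Lemma~18.4]{B} from arcs to all labels.

\begin{lemma}\label{lem:open}
If a dominant loop of label $r$ lies in the Zariski closure of $\sP_p$ in a pole stage, then $r=p$.
\end{lemma}

\begin{proof}
After extending the field, the loop is the output of a wedge $\gamma$ with the single section $0$ and input label $p$. By Lemma~\ref{lem:frame}, the input is dominant and $\partial_t\gamma=\sum_jb_j\partial_j\gamma$ with $b_j\in B$. For $0\ne g\in\cO(X)$, let $c(t)\in K\ps t$ be the lowest $z$-coefficient of $g(\gamma)$. Then
\[
c'(t)=\sum_jb_j(t,0)\,\partial_jc(t).
\]
If $c$ had order $i\ge1$, the left side would have order $i-1$ and the right side order at least $i$. Hence $c(0)\ne0$. By \eqref{eq:val}, $\nu_p(g)=\nu_r(g)$ for all $g$.
\end{proof}

\section{The loop trace counts rational curves}\label{sec:trace}

This section computes the trace for every configuration of the input points. For $k\le3$, maximal boundary, and a general configuration, the count is due to \cite[\S19]{B}.

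Let $K$ be an algebraic closure of $\C(X)$ and let $x\in X(K)$ be the resulting point. For $c\in\Conf_k(K)$, let $\cM(\bp;c)$ be the set of maps $f:\Pj^1_K\to M_K$ such that $f(\infty)=x$, $f^{-1}(D)\subset\{c_1,\dots,c_k\}$, and $f$ has label $p_i$ at $c_i$.

\begin{theorem}\label{thm:count}
Let $p_1,\dots,p_k$ be essential labels, possibly zero.
\begin{enumerate}[(i)]
\item For every $c\in\Conf_k(\C)$, one has $\epsilon(\vartheta_{p_1}\cdots\vartheta_{p_k})=\#\cM(\bp;c)$.
\item If $\cM(\bp;c)\ne\varnothing$ for some $c\in\Conf_k(K)$, then $\epsilon(\vartheta_{p_1}\cdots\vartheta_{p_k})>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Extend all schemes to $K$, and let $o\in\cZ$ be the constant loop $x$ over $a=0$.

\emph{Step 1: a finite scheme of global curves.}
Put $b=\deg G_a$. Let $\cH$ be the affine scheme of tuples $(a,(N_j))$, where $N_j(z)$ is a polynomial of degree at most $b$ with $z^b$-coefficient $g_j(x)$, and the functions $N_j/G_a$ satisfy the equations of $X$. Expansion at the $a_i$ gives a morphism $\cH\to\cZ$.

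Rescaling $z$ grades $\cO(\cH)$, with positive degrees on the $a_i$ and on the remaining coefficients. By Lemma~\ref{lem:global}, the only point over $a=0$ is the constant map. The graded Nakayama lemma shows that $\cH\to\A^k$ is finite. Its completion at the constant map is thus $\widehat\cH=\cH\times_{\A^k}\Spec K\ps a$.

\emph{Step 2: the global curves form a slice.}
Choose a chart and a $K$-point over $o$. After a translation, write it as $(y,0)\in Y\times\A^\infty$. Let $Z\subset Y$ be the piece of $\sP_0$ over $a=0$, which is smooth of dimension $\delta$. By Lemma~\ref{lem:open}, it is the whole reduced fiber over $a=0$ near $y$. We construct $\sigma_1,\dots,\sigma_\delta\in\widehat\cO_{Y,y}$ which restrict to coordinates on $\widehat Z$ and whose zero scheme is $\widehat\cH$.

Let $(R,\fm)$ be an Artinian local $K$-algebra with residue field $K$. Since the chart is \'etale, the $R$-points of $\cZ$ lifting $o$ form the set $\widehat Y(R)\times\fm^\infty$. At such a point the $a_i$ are nilpotent, so $\gamma\in X(R\ls z)$. Choose $\pi:X\to\A^n$ \'etale at $x$, and let
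\[
\Pi(a,\gamma)\in\fm\ps z^n
\]
be the part of $\pi(\gamma)-\pi(x)$ of nonnegative degree in $z$.

If $\Pi=0$, \'etaleness of $\pi$ gives $\gamma\in X(R[z^{-1}])$, with value $x$ at infinity. The pole bounds then say that $G_ag_j(\gamma)$ is a polynomial as in Step~1. The converse is clear. Thus $\{\Pi=0\}=\widehat\cH(R)$.

On the arcs, $\Pi$ is a natural bijection $\widehat Z(R)\times\fm^\infty\to\fm\ps z^n$. Composing $\Pi$ with the inverse of the differential of this bijection gives a map $(\Pi',\Pi'')$ with values in $\fm^\delta\times\fm^\infty$. If an ideal $\mathfrak i\subset R$ is killed by $\fm$, naturality gives
\[
\Pi''(\eta,\tau+\iota)=\Pi''(\eta,\tau)+\iota\qquad(\eta\in\widehat Y(R),\ \tau\in\fm^\infty,\ \iota\in\mathfrak i^\infty).
\]
By induction on the length of $R$, for each $\eta$ there is a unique $\tau(\eta)$ with $\Pi''(\eta,\tau(\eta))=0$. The natural map $\eta\mapsto\Pi'(\eta,\tau(\eta))$ is given by $\delta$ elements $\sigma_i\in\widehat\cO_{Y,y}$. Their zero scheme is the isomorphic image of $\{\Pi=0\}$. They are coordinates on $\widehat Z$ because $\Pi$ is bijective on arcs.

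\emph{Step 3: the trace is a rank.}
If $f\in\cM(\bp;c)$ with $c\in\Conf_k(K)$, the maps $f(z/s)$ lie in the contact locus for $s\ne0$ and tend to $o$. Hence $y\in W$. So if $y\notin W$, all the sets $\cM(\bp;c)$ are empty, and the trace is zero by Proposition~\ref{prop:multi}.

Assume that $y\in W$. By Step~2, $(a,\sigma)$ is a system of parameters of $\widehat\cO_{W,y}$. This ring is reduced of pure dimension $\delta+k$. Thus it is finite over $K\ps{a,\sigma}$, and each of its components dominates the base. Its rank is the intersection multiplicity of $(a,\sigma)$. By Proposition~\ref{prop:multi}, cutting by $a$ gives $\epsilon(\vartheta_{p_1}\cdots\vartheta_{p_k})[\widehat Z]$. Cutting $\widehat Z$ by $\sigma$ gives a reduced point. The trace therefore equals the rank, which is positive. This proves (ii).

\emph{Step 4: computing the rank.}
Let $c\in\Conf_k(\C)$, and take the fiber over the $K\ls s$-point $a=sc$, $\sigma=0$. It is the inverse image of $W$ in the fiber of $\cH$ over $sc$. The points of the latter are the maps $f(z/s)$, with $f$ a $K$-point of $\cH$ over $c$. Their germs are dominant by Lemma~\ref{lem:global}. By Lemma~\ref{lem:open}, such a point maps to $W$ exactly when $f\in\cM(\bp;c)$. It then maps to the open subset $V\subset W$.

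A tangent vector to our fiber at this point is a deformation of the curve which fixes its value at infinity and whose germs remain in the schemes $\sP_{p_i}$. It is thus a section of $f^*T_M(-\log D)$ vanishing at infinity, and it is zero by Lemma~\ref{lem:global}. So $\Spec\widehat\cO_{W,y}\to\Spec K\ps{a,\sigma}$ is unramified along this fiber. The base is normal and every component dominates it, so the map is \'etale there \cite[I.9.5]{SGA}. Its rank is therefore $\#\cM(\bp;c)$.
\end{proof}

By Proposition~\ref{prop:multi}, $R_\Z=\bigoplus_p\Z\vartheta_p$ is a ring. For a prime $\ell$, put $R_\ell=R_\Z/\ell R_\Z$. Define a linear map $\kappa:R_\ell\to R_\ell$ by $\kappa(\vartheta_{\ell p})=\vartheta_p$, and $\kappa(\vartheta_r)=0$ if $r$ is not divisible by $\ell$.

\begin{corollary}\label{cor:congruence}
For all $f,g\in R_\ell$, one has $\epsilon(f^\ell g)=\epsilon(f\,\kappa(g))$.
\end{corollary}

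\begin{proof}
Both sides are additive in $f$ and in $g$, so take $f=\vartheta_v$ and $g=\vartheta_u$. Compute the left side with label $v$ at each $\ell$th root of unity and label $u$ at $0$. The group $\mu_\ell$ acts on this set of curves by rotating the source, so its cardinality is congruent modulo $\ell$ to the number of fixed curves. These are the maps $z\mapsto f_1(z^\ell)$, where $f_1$ has label $v$ at $1$ and a label $u_1$ at $0$ with $\ell u_1=u$. By Theorem~\ref{thm:count}, their number is the right side.
\end{proof}

\section{Multiplication by a distant theta class}\label{sec:far}

The goal of this section is the following statement. It will allow us to isolate any coefficient of an element of $R_\ell$.

\begin{theorem}\label{thm:far}
Let $u\ne0$ and $v$ be essential labels. For all sufficiently large $N$,
\[
[\vartheta_{(N+1)u}](\vartheta_v\vartheta_{Nu})=\begin{cases}1,&v=u,\\0,&v\ne u.\end{cases}
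\]
\end{theorem}

The idea is that for large $N$ the function $z^N$ behaves like a new variable, with respect to which a wedge can be differentiated. We make this precise in an ultraproduct, using the next lemma.

\begin{lemma}\label{lem:derivation}
Let $\cO'\supset\C$ be a valuation ring with maximal ideal $\fm'$ and fraction field $\KK$. Given $0\ne\tau\in\fm'$ and a finite set $E\subset\cO'$, there is a derivation $\partial$ of $\KK$ such that $\partial\tau/\tau$ is a unit of $\cO'$ and $\partial E\subset\fm'$.
\end{lemma}

\begin{proof}
Choose a smooth projective model of $\C(\tau,E)$ on which these finitely many functions define morphisms to $\Pj^1$ and $\operatorname{div}\tau$ has SNC support. They are regular at the center of $\cO'$. In suitable \'etale coordinates at the center, $\tau$ is a unit times $\prod_iy_i^{e_i}$, with $e_1>0$ and $y_1\in\fm'$. Take $\partial=y_1\,\partial/\partial y_1$, and extend it to $\KK$.
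\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:far}]
The case $v=u$ follows from \eqref{eq:leading}. Suppose that the coefficient is nonzero for infinitely many $N$. We show that $\nu_u=\nu_v$.

For each such $N$, Proposition~\ref{prop:multi} and curve selection give a wedge $\gamma$ with input label $v$ at $z=s:=t^e$ and input label $Nu$ at $z=0$. We can take its output over the generic point of $\sP_{(N+1)u}$, so that it is dominant. Choose a frame $\partial_j\gamma$ as in Lemma~\ref{lem:frame}. The algebraically closed field $K$, the integer $e$, and the wedge all depend on $N$. By \eqref{eq:val}, for $0\ne g\in\cO(X)$,
\begin{equation}\label{eq:factor}
g(\gamma)=z^{N\nu_u(g)}(z-s)^{\nu_v(g)}\,U_g,\qquad \ord_zU_g(0,z)=\nu_u(g)-\nu_v(g),
\end{equation}
where $U_g\in B$ is divisible by neither $z$ nor $z-s$. In particular $\nu_u(g)\ge\nu_v(g)$.

\emph{Step 1: the radial vector field in the frame.}
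Fix adapted coordinates $x_i$ for $u$, put $u_i=\nu_u(x_i)$, and let $\xi=\sum_iu_ix_i\,\partial/\partial x_i$. Write
\[
\xi(\gamma)=\sum_jF_j\,\partial_j\gamma,\qquad F_j\in\operatorname{Frac}B.
\]
Thus $F=\mathsf m^{-1}(u_i)_i$, where $\mathsf m_{ij}=\partial_jx_i(\gamma)/x_i(\gamma)$.

Express the $x_i$ and the function $h$ of \eqref{eq:omega} as ratios of finitely many elements $g\in\cO(X)$. Let $\mathcal S$ be the list consisting of $z-s$ and the corresponding $U_g$. Then
\begin{equation}\label{eq:monomial}
x_i(\gamma)=z^{Nu_i}\prod_{\varphi\in\mathcal S}\varphi^{\,n_{i\varphi}}.
\end{equation}
Since $\nu_u(h)=0$, the function $h(\gamma)$ is a Laurent monomial in the $\varphi$. All these exponents of $\varphi$ are independent of $N$. Moreover $\det\mathsf m=J/h(\gamma)$, with $J$ a unit. Hence there is a power $H$ of $\prod_\varphi\varphi$, with exponent independent of $N$, such that $H\mathsf m^{-1}/\varphi$ has entries in $B$ for every $\varphi\in\mathcal S$. By \eqref{eq:factor}, $d=\ord_zH(0,z)$ is independent of $N$, and $H(t,0)\ne0$.

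Replace $t$ by a root so that $H$ is a unit times $\prod_{i=1}^d(z-z_i)$, with $0\ne z_i\in tK\ps t$. For $\lambda\ge1$, put
\[
\chi_\lambda(\zeta)=\prod_{\ord_tz_i=\lambda}(\zeta-z_i/t^\lambda).
\]
Its roots are units of $K\ps t$. Weierstrass division and partial fractions give
\begin{equation}\label{eq:partial}
F_j=F_j^0+\sum_\lambda\frac{\varrho_{j\lambda}(z/t^\lambda)}{\chi_\lambda(z/t^\lambda)},\qquad F_j^0\in B,\quad \varrho_{j\lambda}\in K\ls t[\zeta],\quad\deg\varrho_{j\lambda}<\deg\chi_\lambda.
\end{equation}

\emph{Step 2: for large $N$, every $\varrho_{j\lambda}$ has coefficients in $tK\ps t$.}
Otherwise choose an offending pair $(j,\lambda)$ for each of infinitely many $N$, and write $\varrho=\varrho_{j\lambda}$ and $\chi=\chi_\lambda$. We may assume that $j$ and the multiplicities of the roots of $\chi$ are independent of $N$. We may assume the same of which root, if any, corresponds to the section $z=s$. Such a root equals $1$, since then $\lambda=e$.

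Substitute $z=t^\lambda\zeta$, put $\tau=t^{N\lambda}$, and add $\zeta^N$ to the list $\mathcal S$. Then \eqref{eq:monomial} holds with $\tau^{u_i}$ in place of $z^{Nu_i}$. Elements of $B$ become elements of $K[\zeta]\ps t$, which can be divided with remainder by monic polynomials. The series $H$ becomes the product of $\chi$, a power of $t$ with exponent at most $d\lambda$, and a unit modulo $\chi$. Also $\zeta^N$ is a unit modulo $\chi$. We obtain the following congruences, valid in $K\ls t\ps{\zeta-b}$ for every root $b$ of $\chi$.
\begin{enumerate}[(a)]
\item Each $\varphi\in\mathcal S$ is congruent modulo $\chi^2$ to a polynomial $\widetilde\varphi\in K\ps t[\zeta]$ of degree less than $2d$.
\item Each entry of $\chi\,\mathsf m^{-1}/\varphi$ is congruent modulo $\chi$ to a polynomial in $t^{-d\lambda}K\ps t[\zeta]$ of degree less than $d$.
\item $\chi F_j\equiv\varrho$ modulo $\chi$.
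\end{enumerate}
The polynomials in (a) and (b) do not depend on $b$.

Choose a nonprincipal ultrafilter on our set of integers $N$, and let $\KK$ be the ultraproduct of the fields $K\ls t$. For $c=(c_N)\in\KK$, consider the limit along the ultrafilter
\[
\lim_N\frac{\ord_tc_N}{N\lambda_N}\in[-\infty,\infty].
\]
The elements with nonnegative limit form a valuation ring $\cO'\supset\C$, and those with positive limit form its maximal ideal $\fm'$. We have $\tau\in\fm'$, whereas $t^\lambda$ is a unit of $\cO'$. Thus $\chi$ and all the polynomials in (a) and (b) define elements of $\cO'[\zeta]$. By Lemma~\ref{lem:derivation}, choose a derivation $\partial$ of $\KK$ such that $\partial\tau/\tau$ is a unit and all $\partial\widetilde\varphi$ lie in $\fm'[\zeta]$.

Fix a root $b\in\KK$ of $\chi$. Laurent expansions at this root whose pole orders are bounded in $N$ pass coefficientwise to $\KK\ls{\zeta-b}$, compatibly with sums and products. We obtain a loop $\gamma_b$, tangent vectors $(\partial_i\gamma)_b$ along it, and the congruences (a)--(c). Extend $\partial$ to $\KK\ls{\zeta-b}$ by $\partial\zeta=0$. It preserves $\KK\ps{\zeta-b}$. By \eqref{eq:monomial}, the $j$th coordinate of $\partial\gamma_b$ in the frame $(\partial_i\gamma)_b$ is
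\begin{equation}\label{eq:coordinate}
\frac{\partial\tau}{\tau}F_j+\sum_{i,\varphi}n_{i\varphi}\,\frac{(\mathsf m^{-1})_{ji}}{\varphi}\,\partial\varphi.
\end{equation}

This expression is regular at $b$. Indeed, by Cramer's rule it is a value of $\Omega$ on our tangent vectors, divided by the unit $J$. If $b$ does not correspond to $z=s$, then $\gamma_b$ is an arc in $X$ and all these vectors are regular. If it does, use \eqref{eq:omega} in coordinates $y_1,\dots,y_n$ adapted to $v$. The unit in that formula and the functions $\partial_iy_l(\gamma)/y_l(\gamma)$ are regular at $z=s$ for every $N$, hence also in the limit. The functions $\partial y_l(\gamma_b)/y_l(\gamma_b)$ are regular because $\partial b=\partial1=0$.

Multiply \eqref{eq:coordinate} by $\chi$ and reduce modulo $\chi$. The result is zero at every root. By (a), $\partial\varphi\equiv\partial\widetilde\varphi$ modulo $\chi$. It follows from (b) and (c) that $\varrho$ is congruent modulo $\chi$ to an element of $\fm'[\zeta]$. Since $\chi\in\cO'[\zeta]$ is monic and $\deg\varrho<\deg\chi$, we get $\varrho\in\fm'[\zeta]$. So the coefficients of $\varrho$ have positive $t$-order for some of our $N$, a contradiction.

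\emph{Step 3: the two valuations agree.}
Fix $N$ for which Step~2 applies, and put $f_j=F_j^0(0,0)\in K$. Each fraction in \eqref{eq:partial} vanishes at $t=0$, and its value at $z=0$ lies in $tK\ps t$. Hence
\[
F_j(0,z)=f_j+O(z),\qquad F_j(t,0)=f_j+O(t).
\]
By Lemma~\ref{lem:frame}, there are $P_j,E_j\in B$ with
\begin{equation}\label{eq:fields}
z(z-s)\,\partial_z\gamma=\sum_jP_j\,\partial_j\gamma,\qquad \Bigl(z\partial_z+\frac te\,\partial_t\Bigr)\gamma=\sum_jE_j\,\partial_j\gamma.
\end{equation}
Along a dominant loop of label $mu$, the logarithmic vector given by $z\partial_z$ has the same value at $z=0$ as $m\xi$. Applying this to the output and to the input at $0$ gives
\[
P_j(0,z)=(N+1)f_jz+O(z^2),\qquad P_j(t,0)=-Ns\,(f_j+O(t)),\qquad E_j(0,0)=(N+1)f_j.
\]
The first two formulas determine $P_j$ modulo $(z^2,zt,st)$. Therefore $P_j(t,s)=s\,(f_j+O(t))$.

Let $0\ne g\in\cO(X)$. By \eqref{eq:factor}, the leading coefficient of $g(\gamma)$ along $z=s$ is
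\[
s^{N\nu_u(g)}U_g(t,s)=ct^i+\cdots,\qquad c\in K^\times,\quad i\ge eN\nu_u(g).
\]
Apply the two identities \eqref{eq:fields} to $g$. Take leading coefficients first in $z-s$ and then in $t$. This yields
\[
\nu_v(g)\,c=\sum_jf_j\,\partial_jc,\qquad \Bigl(\nu_v(g)+\frac ie\Bigr)c=(N+1)\sum_jf_j\,\partial_jc.
\]
Thus $i=eN\nu_v(g)$, so $\nu_v(g)\ge\nu_u(g)$. The reverse inequality was noted after \eqref{eq:factor}. Hence $\nu_v=\nu_u$ and $v=u$.
\end{proof}

\section{The radical of the trace}\label{sec:radical}

We now prove parts (i) and (iii) of Theorem~\ref{thm:radical}, and deduce Theorem~\ref{thm:sing}.

\subsection{The radical modulo a prime}
Let $I_\ell\subset R_\ell$ be the radical of the trace pairing. It is an ideal, and Corollary~\ref{cor:congruence} shows that $\kappa(I_\ell)\subset I_\ell$.

\begin{lemma}\label{lem:spanned}
The ideal $I_\ell$ is spanned by theta classes. Whether $\vartheta_u$ belongs to $I_\ell$ depends only on the stratum of $u$.
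\end{lemma}

\begin{proof}
Let $f\in I_\ell$ and suppose that $c=[\vartheta_u]f\ne0$. We prove $\vartheta_u\in I_\ell$ by induction on $w(u)$. For a large power $L=\ell^j$, put
\[
f'=\kappa^j(f\,\vartheta_{(L-1)u})\in I_\ell.
\]
Then $[\vartheta_u]f'=c$. This is Theorem~\ref{thm:far} if $u\ne0$, and it is clear if $u=0$. Let $w(f)$ be the largest weight in $f$. By \eqref{eq:leading}, every label $r$ in $f'$ satisfies $Lw(r)\le w(f)+(L-1)w(u)$. Hence $w(r)\le w(u)$ for large $L$.

Repeat the operation, with $L$ large for $f'$, to obtain $f''\in I_\ell$. A term of $f''$ of weight $w(u)$ comes from the leading part of $\vartheta_r\vartheta_{(L-1)u}$, where $r$ has weight $w(u)$ and its contact vector is congruent to that of $u$ modulo $L$. For $L>w(u)$ the two contact vectors are equal. Distinct strata contained in the same divisors have disjoint closures, so \eqref{eq:leading} forces $r=u$. Thus $f''$ is $c\vartheta_u$ plus terms of smaller weight. Those terms lie in $I_\ell$ by induction, and so does $\vartheta_u$.

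Now suppose that $\vartheta_u\in I_\ell$ and that $u'$ has the same stratum. For large $L=\ell^j$, the difference $Lu'-u$ is a label with that stratum. The product $\vartheta_u\vartheta_{Lu'-u}$ contains $\vartheta_{Lu'}$ with coefficient one. By the first part, $\vartheta_{Lu'}\in I_\ell$. Applying $\kappa^j$ gives $\vartheta_{u'}\in I_\ell$.
\end{proof}

\begin{proposition}\label{prop:modl}
For all but finitely many $\ell$, the ideal $I_\ell$ is spanned by the theta classes with inaccessible stratum.
\end{proposition}

\begin{proof}
If the stratum of $p$ is inaccessible, Theorem~\ref{thm:count}(i) gives $\epsilon(\vartheta_p\vartheta_r)=0$ in $\Z$ for all $r$.

For each accessible stratum $S$, choose a curve as in the definition. Mark a point mapping to $S$, with label $p_S$, and all other points mapping to $D$. All the resulting labels are essential. Theorem~\ref{thm:count}(ii) gives $b_S\in R_\Z$ with $\epsilon(\vartheta_{p_S}b_S)>0$. If $\ell$ divides none of these finitely many integers, then no $\vartheta_{p_S}$ lies in $I_\ell$. Apply Lemma~\ref{lem:spanned}.
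\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radical}(i) and (iii)]
We have just seen that the inaccessible theta classes lie in the radical of $R_X$. If the radical were larger, it would contain a primitive integral combination of accessible theta classes. Its reduction modulo a large prime would contradict Proposition~\ref{prop:modl}. This proves (i).

Suppose that $\operatorname{div}\Omega=-D$, so that there are no inessential divisors. For small rational $\eta>0$, the pair $(M,D-\eta A)$ is klt and $-(K_M+D-\eta A)\equiv\eta A$ is ample. Hence $M$ is rationally connected \cite{Z}. Any two points of $M_K$ then lie on an irreducible rational curve \cite[IV.3.9]{K}, so every stratum is accessible.

Suppose instead that $X$ contains a torus $T$ on which $\Omega$ is invariant. Choose a dominant loop $\gamma$ of a given essential label $p$. It is a loop in $T$, so it has the form $\lambda(z)\gamma_1(z)$ for a cocharacter $\lambda$ and an arc $\gamma_1$ in $T$. By Lemma~\ref{lem:dominant}, $\gamma_1(0)$ is generic in $T$. Hence $\nu_p$ is the monomial valuation of $T$ defined by $\lambda$. The curve $z\mapsto\lambda(z)x$ has this valuation at $0$, and therefore has label $p$ there. Both its ends are dominant by Lemma~\ref{lem:dominant}, so it avoids the inessential divisors.
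\end{proof}

\subsection{Singularities of the mirror}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
By \eqref{eq:leading} and induction on weight, $R_\Z$ is generated by the finitely many $\vartheta_p$ whose contact orders are at most one. Let $\ell$ be large enough that $I_\ell=0$. For $f,g,b\in R_\ell$, two applications of Corollary~\ref{cor:congruence} give
\[
\epsilon\bigl(b\,\kappa(f^\ell g)\bigr)=\epsilon(b^\ell f^\ell g)=\epsilon\bigl(bf\,\kappa(g)\bigr).
\]
By nondegeneracy, $\kappa(f^\ell g)=f\kappa(g)$. Since $\kappa(1)=1$, the map $\kappa$ is a Frobenius splitting.

For $0\ne f\in R_\ell$, choose $g$ with $\epsilon(fg)=1$. For large $j$, the operator $\kappa^j$ kills every nonconstant term of $fg$, so $\kappa^j(fg)=1$. Thus $b\mapsto\kappa^j(gb)$ splits the map $R_\ell\to F^j_*R_\ell$ which sends $1$ to $f$. This is strong $F$-regularity.

Strongly $F$-regular rings are normal, Cohen--Macaulay, and $F$-rational \cite{HH}. Since $R_\Z$ is flat and of finite type over $\Z$, the scheme $\check X$ is normal, Cohen--Macaulay, and of $F$-rational type. It therefore has rational singularities \cite{S}. It is connected by \cite[Theorem~16.4]{B}, hence irreducible.
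\end{proof}

\section{Comparison with the Gross--Siebert algebra}\label{sec:GS}

It remains to identify the traces of the two algebras. We use the algebra of \cite[Theorem~1.15]{GS} for the effective representative $\operatorname{div}\Omega+D$ of $K_M+D$. It is commutative, associative, and unital, and its basis is indexed by the essential labels. A term $q^\beta\vartheta^{\GS}_r$ of $\vartheta^{\GS}_p\vartheta^{\GS}_{p'}$ satisfies $A\cdot\beta+w(r)=w(p)+w(p')$, so products are finite sums. The weak Frobenius structure theorem states that, for $k\ge2$ and nonzero essential labels,
\begin{equation}\label{eq:weak}
[q^\beta\vartheta_0^{\GS}](\vartheta^{\GS}_{p_1}\cdots\vartheta^{\GS}_{p_k})=L_\beta(\bp).
\end{equation}
See \cite[\S9]{GS} for $k\le3$ and \cite[Theorem~1.3]{J2} in general.

\subsection{The descendants are naive counts}
Let $\cM_\beta(\bp;c)\subset\cM(\bp;c)$ consist of the curves of class $\beta$. The following extends the enumerativity theorem of \cite{J1} to arbitrary boundary in our affine setting.

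\begin{proposition}\label{prop:enum}
For $k\ge2$, nonzero essential labels, and $c\in\Conf_k(\C)$, one has $L_\beta(\bp)=\#\cM_\beta(\bp;c)$.
\end{proposition}

\begin{proof}
We impose the point constraint at the geometric generic point $x$. Let $f:C\to M$ be a stable logarithmic map over an algebraically closed field $K'\supset K$ with $f(x_{\out})=x$. Let $C_0$ be the component containing $x_{\out}$. A \emph{branch} at a component is a connected component of the closure of its complement.

We use logarithmic balancing \cite[\S1.4]{GSlog}. The degree of $D_i$ on a branch is the sum of the contact orders of its markings, minus the contact order at the attaching node, measured from the component to which it is attached. If that component is not mapped into $D$, the latter order is nonnegative. An unmarked branch at such a component would have $A$-degree at most zero, so it would be contracted and unstable. Hence there are no such branches. Also, such a component meets $D$ only at special points.

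\emph{Step 1: the descendant fixes the source.}
The component $C_0$ has at least two special points besides $x_{\out}$. Otherwise it would be contracted by Lemma~\ref{lem:global}, and unstable. Each of these points leads to a marking. Thus $C_0$ survives in the stabilized source, and $\psi_{\out}$ is pulled back from $\overline{\cM}_{0,k+1}$. There $\psi_{\out}^{k-2}$ is the class of a point. So $L_\beta(\bp)$ is the virtual degree of the fiber over $(\Pj^1;c_1,\dots,c_k,\infty)$.

On this fiber, $C_0$ is this marked line. The germs of $f|_{C_0}$ are dominant by Lemma~\ref{lem:global}. Each $c_i$ is either the $i$th marking or the attaching node of a branch carrying only that marking.

\emph{Step 2: there are no branches.}
Suppose that a component $C_1$ is attached at $c_i$, and let $r$ be the label of $f|_{C_0}$ there. Choose a coordinate $\zeta$ on $C_1$ with the node at $0$ and with $\infty$ leading to the marking. All other special points of $C_1$ lead to unmarked branches. We show that there are none and that $f$ contracts $C_1$. This will contradict stability.

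If $r=0$, the node maps to the generic point of $X$. Hence there are no unmarked branches at $C_1$, and $f|_{C_1}$ is constant by Lemma~\ref{lem:global}.

Assume $r\ne0$. Pull the logarithmic map back to the standard log point over $K'$, with generator $t$, and put $E=\Omega^1_{K'/\C}\oplus K'\dlog t$. The sheaf of logarithmic differentials of $C$ over $\C$ is an extension of $\omega_C^{\log}$ by $\cO_C\otimes E$. Therefore $f^*\Omega$ determines an element
\[
\theta=\theta'+\dlog t\wedge\theta''\ \in\ H^0(C,\omega_C^{\log})\otimes\textstyle\bigwedge^{n-1}E,
\]
where $\theta'$ and $\theta''$ do not involve $\dlog t$. A section of $\omega_C^{\log}$ vanishes on every unmarked branch. Its restriction to $C_1$ is thus a multiple of $\dlog\zeta$, determined by its residue on $C_0$ at $c_i$. Since $C_0$ maps generically to $X$, we have $\theta''|_{C_0}=0$. Hence $\theta''|_{C_1}=0$, and $\theta|_{C_1}$ has poles only at $0$ and $\infty$.

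Choose adapted coordinates for $r$. Make a unimodular monomial change of the boundary coordinates, obtaining $y_1,\dots,y_n$ with $\nu_r(y_1)>0$ and $\nu_r(y_j)=0$ for $j\ge2$. The logarithmic equation of the node has the form $z\zeta=t^e$ with $e>0$. So at the generic point of $C_1$, the logarithmic pullback of $y_1$ is $t^m\varphi_1$ with $m=e\nu_r(y_1)>0$, and that of $y_j$ is $\varphi_j$ for $j\ge2$. Here all $\varphi_j\in K'(\zeta)^\times$. By \eqref{eq:omega},
\[
f^*\Omega=\pm\,(h\circ f)\,(\dlog\varphi_1+m\dlog t)\wedge\dlog\varphi_2\wedge\cdots\wedge\dlog\varphi_n.
\]

The functions $\varphi_2,\dots,\varphi_n$ are regular at $\zeta=0$. Their values there are algebraically independent, because the germ on $C_0$ is dominant. Their differentials in the directions of $K'/\C$ are therefore linearly independent. The equation $\theta''|_{C_1}=0$ says that $d\varphi_2\wedge\cdots\wedge d\varphi_n$ has no $d\zeta$-component. It follows that $\varphi_2,\dots,\varphi_n$ are constant in $\zeta$. These functions include the coordinates along the stratum, so $f$ contracts $C_1$.

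Now $\theta|_{C_1}$ is $(\partial_\zeta\varphi_1/\varphi_1)\,d\zeta$ times a nonzero constant form. Hence $\varphi_1$ has no zero or pole outside $0$ and $\infty$. All contact orders at the node of an unmarked branch would thus vanish, and the branch would have $A$-degree zero. So there is no such branch.

\emph{Step 3: multiplicities.}
By Step~2, the fiber consists of the maps in $\cM_\beta(\bp;c)$, each with its unique logarithmic enhancement. They have no automorphisms. With the source and output fixed, their deformation and obstruction spaces are $H^0$ and $H^1$ of
\[
f^*T_M(-\log D)(-\infty)\cong\cO(-1)^{\oplus n},
\]
by Lemma~\ref{lem:global}. Both vanish, so each map contributes one.
\end{proof}

Combining this with \eqref{eq:weak} gives
\begin{equation}\label{eq:GScount}
[q^\beta\vartheta_0^{\GS}](\vartheta^{\GS}_{p_1}\cdots\vartheta^{\GS}_{p_k})=\#\cM_\beta(\bp;c)\qquad(c\in\Conf_k(\C)).
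\end{equation}
This holds for all $k\ge1$ and all essential labels. Indeed, zero labels can be dropped from both sides, and the case of at most one nonzero label follows from Lemma~\ref{lem:global}.

\subsection{Proofs of the comparison theorems}

\begin{proof}[Proof of Theorem~\ref{thm:radical}(ii) and Theorem~\ref{thm:main}]
Let $\Phi$ be the linear isomorphism $\vartheta_p\mapsto\vartheta_p^{\GS}$, and let $\epsilon_{\GS}$ be the coefficient of $\vartheta_0^{\GS}$ on $R^{\GS,1}$. Theorem~\ref{thm:count} and \eqref{eq:GScount} give
\[
\epsilon(a_1\cdots a_k)=\epsilon_{\GS}\bigl(\Phi(a_1)\cdots\Phi(a_k)\bigr).
\]
The case $k=2$ shows that $\Phi$ identifies the radicals. The cases $k=2,3$ give
\[
\epsilon_{\GS}\bigl((\Phi(ab)-\Phi(a)\Phi(b))\,\Phi(c)\bigr)=\epsilon(abc)-\epsilon(abc)=0
\]
for all $a,b,c$. Hence $\Phi$ is multiplicative modulo the radical. This proves Theorem~\ref{thm:radical}(ii).

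For a positive log Calabi--Yau pair the radical is zero, by parts (i) and (iii) of that theorem. This gives parts (i) and (ii) of Theorem~\ref{thm:main}. Part (iii) is Theorem~\ref{thm:count}(i) together with Proposition~\ref{prop:enum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Let $\widetilde M$ be the fiber product over $M$ of the bundles $\Pj(\cO\oplus L_j)$. Let $\widetilde D$ consist of the inverse image of $D$ and all the zero and infinity divisors. The relative logarithmic tangent bundle is trivial, so $K_{\widetilde M}+\widetilde D\sim0$. The sum of the zero and infinity divisors is relatively ample, and it becomes ample after adding a large multiple of the pullback of $A$. Thus $(\widetilde M,\widetilde D)$ is a positive log Calabi--Yau pair with interior $\widetilde X$.

A loop in $\widetilde X$ is a loop $\gamma$ in $X$ together with nonzero meromorphic sections of the $\bar\gamma^*L_j$. Its label $(p,\lambda)$ records the label of $\gamma$ and the orders of these sections.

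A curve $f\in\cM(\bp;c)$ lifts with labels $(p_i,\lambda_i)$ exactly when each $f^*L_j$ has a rational section with divisor $\sum_i\lambda_{ij}c_i$. This happens exactly when $f$ has class $\beta=\sum_i\lambda_i$. The lift with a prescribed value at infinity is then unique. The sets $\cM(\bp;c)$ do not change when $K$ is enlarged, by Step~1 of the proof of Theorem~\ref{thm:count}. That theorem for $\widetilde X$, together with \eqref{eq:GScount}, gives
\[
\epsilon\Bigl(\prod_i\vartheta_{(p_i,\lambda_i)}\Bigr)=\#\cM_\beta(\bp;c)=[q^0\vartheta_0^{\GS}]\Bigl(\prod_iq^{-\lambda_i}\vartheta^{\GS}_{p_i}\Bigr).
\]
So the linear isomorphism in the statement preserves the two-input and three-input traces. The trace pairing on $R_{\widetilde X}$ is nondegenerate by Theorem~\ref{thm:main}(i). The preceding argument shows that the isomorphism is multiplicative.

In particular, the coefficient of $q^\beta\vartheta_r^{\GS}$ in $\vartheta^{\GS}_p\vartheta^{\GS}_{p'}$ equals $[\vartheta_{(r,-\beta)}](\vartheta_{(p,0)}\vartheta_{(p',0)})$. This is a nonnegative integer by Proposition~\ref{prop:multi}.
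\end{proof}

\end{document}
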